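# Calibrated Community Recovery for General Sparse Stochastic Block Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stochastic block model with a fixed number of communities, an arbitrary positive connectivity matrix, and bounded average degree. The cavity method predicts that an efficient algorithm can be as accurate as belief propagation supplied with a vanishing fraction of the true labels. Existing proofs of this prediction require symmetry, a strong signal, or large degrees. We remove all three requirements. Our method, CARAT, generates a bounded list of labelings and chooses among them by calibrating observed statistics against their expectations under a tractable tree model. It uses no labels, does not know the connectivity matrix, and takes $O(n\log n)$ arithmetic operations. It attains the predicted accuracy up to any fixed tolerance, for all but countably many rescalings of each connectivity matrix. The guarantee for the list holds for all community proportions. The guarantee for the chosen labeling holds for equal proportions and for almost all others.

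## 1 Introduction

### 1.1 Background

Many networks contain hidden groups and have degrees that do not grow with their size. The standard model for them is the sparse stochastic block model (SBM). Each vertex $v\in[n]$ independently receives a type $\sigma_v\in[q]$ with law $\pi$. Given the types, each pair $\{u,v\}$ is independently an edge with probability $Q_{\sigma_u\sigma_v}/n$, where $Q$ is symmetric. Errors are unavoidable in this regime, and the question is how large one can make the agreement
$$
\operatorname{agr}(\widehat\sigma)=\max_{\gamma}\frac1n\sum_{v=1}^n\mathbf 1\{\gamma(\widehat\sigma_v)=\sigma_v\},
$$
where $\gamma$ ranges over the permutations of $[q]$.

Decelle et al. (2011) predicted that the answer for efficient algorithms is given by belief propagation (BP) started from infinitesimal information; see also Ricci-Tersenghi et al. (2019). To state this precisely, consider a random tree whose root has a type drawn from $\pi$. A vertex of type $a$ independently has $\mathrm{Poisson}(tQ_{ab}\pi_b)$ children of each type $b$, and we call $t$ the *density*. Each vertex is independently a *seed* with probability $\delta$, meaning that its type is revealed. Let $\alpha(t,\delta)$ be the optimal probability of guessing the root type from the whole tree and its seeds. Deleting edges or seeds at random shows that it is nondecreasing in both arguments. Define
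$$
\alpha(t)=\lim_{\delta\downarrow0}\alpha(t,\delta),\qquad \alpha_*=\lim_{t\uparrow1}\alpha(t).\tag{1}
$$

Neighborhoods in the SBM converge to this tree with $t=1$. Hence $\alpha(1)$ is the accuracy of BP with a vanishing fraction of seeds, and no local algorithm does better with such information. The prediction has two halves: this accuracy can be reached in polynomial time from the graph alone, and it cannot be exceeded. This paper concerns the first half.

### 1.2 Related Works

One line of work obtains positive correlation with the types under the Kesten–Stigum (KS) condition $\lambda_2^2>\lambda_1$, where $\lambda_1\ge|\lambda_2|\ge\cdots$ are the eigenvalues of $Q\operatorname{diag}(\pi)$ (Massoulié, 2014; Mossel et al., 2018; Bordenave et al., 2018; Abbe and Sandon, 2018). Liu et al. (2021) treat planted models whose *uninformative* BP fixed point is unstable. Recent work covers the Bethe Hessian (Dong and McKenzie, 2026) and non-uniform hypergraphs (Fernandez et al., 2026). These results do not give the accuracy in (1). Evidence for hardness below the KS threshold is given by Ding et al. (2025).

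A second line refines an initial labeling by BP. For two symmetric communities it reaches the optimal accuracy (Mossel et al., 2016; Yu and Polyanskiy, 2023). Gu and Polyanskiy (2023) treat symmetric models with more communities, at a margin above the KS threshold. Chin and Sly (2021), the closest work for general models, require a sufficiently strong signal. Mossel and Xu (2016) study two communities with unequal, large degrees. Kanade et al. (2016) study what a small fraction of seeds adds.

General models raise a further difficulty. Once some groups are partly known, other groups can become detectable although their eigenvalues violate the KS condition. The relevant instability then occurs at an *informative* BP fixed point, which has no closed form. To our knowledge, no earlier algorithm is proved to reach these transitions.

### 1.3 Contributions

We propose *Community Assignment by Repeated Amplification and Tree calibration* (CARAT) and prove that it attains $\alpha_*$ up to any fixed tolerance.

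The calibration principle comes from Zhang et al. (2026), who build on indirect inference (Gouriéroux et al., 1993). To reduce bias in semiparametric regression, they match an initial estimator to its expectation under a tractable approximating model. In our problem, the initial estimators are labelings with unknown and dependent errors. Held-out edges turn each of them into noisy vertex marks governed by finitely many unknown intensities. Matching local statistics to a marked tree model then reveals the accuracy of each resulting classifier, without any true labels.

Two further results show that some classifier is good enough. The first is a dichotomy on the tree: either the current marks already yield the accuracy of vanishing seeds, or a local statistic of vertex pairs has arbitrarily large signal-to-noise ratio. It extends the robust reconstruction argument of Janson and Mossel (2004) to informative fixed points, and uses a monotonicity device related to Montanari (2008).

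The second result turns such a statistic into a global estimate by repeated squaring, with fresh edges in each product. Graph splitting is standard (Abbe, 2018). Fresh samples in power iteration appear in Feldman et al. (2015), random orientation in Bordenave et al. (2023), and held-out subgraph counts in Abbe et al. (2023).

### 1.4 Organization and Notation

Section 2 describes the method and Section 3 states the theory. Section 4 treats a hierarchical example, and Section 5 discusses what remains open. The proofs for Section 3 are in Supplements A–E.

We write $Q_{\min},Q_{\max},\pi_{\min}$ for extreme entries. The norm $\|\cdot\|$ is Euclidean for vectors and the operator norm for matrices, and $\|\cdot\|_F$ is the Frobenius norm. The $n\times n$ matrix $A$ has entries $A_{uv}=Q_{\sigma_u\sigma_v}/n$, so $\|A\|\le Q_{\max}$. In a tree, $o$ is the root, $|u|$ is the depth of $u$, and $u^-$ is its parent. Constants $C$ may change between lines and never depend on $n$.

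## 2 Methodology

### 2.1 Tree Approximating Model and Initial Estimators

The approximating model is the tree of Section 1.1, without seeds, in which each vertex $v$ carries $m\ge0$ marks. Given the types, the marks $N_{vj}$ are independent $\mathrm{Poisson}(\Lambda_{\sigma_vj})$ variables, where $\Lambda\in[0,\infty)^{q\times m}$. Let $Y$ be the marked tree with its types hidden, and let $Y_R$ be its restriction to depth at most $R$. Marked trees are considered up to isomorphism.

We use three kinds of finite tables.

- A *local function* is a finite linear combination of indicators $\mathbf 1\{Y_R=y\}$.
- A *local kernel* is a function $\kappa(Y_R,u)$ that vanishes unless $|u|=\ell$ and $Y_R$ lies in a given finite set. Here $R\ge2\ell$.
- A *classifier* $\psi(Y_R)\in[q]$ is a function that equals $1$ outside a finite set.

On a marked graph, a table is evaluated at $v$ using the subgraph formed by the walks of length at most $R$ from $v$. If that subgraph is not a tree, it matches no entry. A local kernel thus gives a matrix $\kappa(v,u)$. Because $R\ge2\ell$, this matrix has boundedly many nonzero entries in each row and each column.

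Fix tuning parameters $s\in(0,1)$ and $k\in\mathbb N$. Put $\varepsilon=(1-s)/(10q)$ and $J=\lceil\log_2\log_2n\rceil+1$. Orient each edge at random, and assign each arc independently to at most one of the following sets:

- $G_1$, with probability $s$;
- $H_{m,j}$ or $H'_{m,j}$, each with probability $2\varepsilon2^{-j}$, for $1\le m<q$ and $0\le j<J$;
- $H^*_m$, with probability $2\varepsilon$, for $1\le m<q$.

These probabilities sum to less than one. We ignore directions in $G_1$, and identify the other sets with their adjacency matrices.

The graph $G_1$ starts without marks. An *instruction* consists of a local kernel $\kappa$, local functions $F_i,F_i'$ for $i\in[q]$, and a number $M>0$. Stage $m$ uses an instruction to create the $m$th mark, as follows.

1. Evaluate the tables on $G_1$ with its current marks, and set
$$
K_0(v,u)=\kappa(v,u)-\frac1n\sum_{i=1}^qF_i(v)F_i'(u).\tag{2}
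$$
2. For $0\le j<J$, set
$$
K_{j+1}=\varepsilon^{-2}4^j\,K_jH_{m,j}H'_{m,j}K_j^{\mathsf T}.\tag{3}
$$
3. Draw $z\sim\mathcal N(0,I_n)$. Let $h$ be $K_Jz$, rescaled to $\|h\|^2=n$ if it is nonzero. Let $h^M$ be $h$ with its entries clipped to $[-M,M]$, and put $p_u=(1+h_u^M/M)/2$.
4. Keep each arc $v\to u$ of $H_m^*$ independently with probability $p_u$. The new mark of $v$ is the number of kept arcs leaving $v$.

For each number of marks, enumerate the classifiers and the instructions with rational entries, and retain the first $k$ of each. A *branch* is a sequence of at most $q-1$ retained instructions, applied in order. A *candidate* is the labeling obtained by applying a retained classifier at the end of a branch. There are at most $qk^q$ candidates, and they are our initial estimators.

### 2.2 The CARAT Methodology

Consider a branch of length $m$. Its approximating model has density $s$ and parameter $\theta=(Q,\Lambda)$. Let $\Theta_{m,k}$ be the compact set on which the entries of $Q$ lie in $[1/k,k]$ and those of $\Lambda$ lie in $[0,k]$.

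For an event $E=\{Y_R=y\}$, let $\widehat T(E)$ be the fraction of vertices of the marked graph $G_1$ at which $E$ occurs. Let $T_\theta(E)$ be its probability under the approximating model. The calibrated parameter is
$$
\widehat\theta\in\operatorname*{argmin}_{\theta\in\mathcal G}\sum_{E\in\mathcal S}\big|\widehat T(E)-T_\theta(E)\big|.\tag{4}
$$
The finite family $\mathcal S$ and the finite grid $\mathcal G\subset\Theta_{m,k}$ depend only on $(\pi,s,k,m)$ and are specified in Supplement E. The agreement that the model implies for a classifier is
$$
V(\psi,\theta)=\max_\gamma\Pr\nolimits_\theta\{\gamma(\psi(Y_R))=\sigma_o\}.
$$
CARAT returns the candidate with the largest $V(\psi,\widehat\theta)$. The parameter $\theta$ need not be identifiable, since only $V$ is used.

The matrix $K_J$ is never formed. It is a product of $O(2^J)=O(\log n)$ factors, each of which is sparse or sparse plus bounded rank. The graph has $O(n)$ edges with probability tending to one. For fixed $(s,k)$, the method then takes $O(n\log n)$ arithmetic operations.

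## 3 Theory

### 3.1 Tree Approximation

**Assumption M.1.** The parameters $q$, $\pi$ and $Q$ are fixed, and all entries of $\pi$ and $Q$ are positive.

This assumption allows unequal degrees, repeated eigenvalues and singular $Q$.

It is convenient to work in a *Poisson version* of the oriented graph. There, each ordered pair $(u,v)$, including $u=v$, independently carries $\mathrm{Poisson}(A_{uv}/2)$ arcs. Given $\sigma$, the sets in Section 2.1 are then independent and have independent Poisson entries.

For an oriented simple graph with $e$ edges, the ratio of its true probability to its Poisson probability is at most $\exp(Q_{\max}e/n+Q_{\max}/2)$. Moreover, $e\le Q_{\max}n$ with probability tending to one. Therefore, for any events concerning the types and the algorithm,
$$
\Pr\nolimits_{\rm SBM}(\cdot)\le C_0\Pr\nolimits_{\rm Poisson}(\cdot)+o(1),\qquad C_0=e^{Q_{\max}^2+Q_{\max}}.\tag{5}
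$$

In the Poisson version, given everything before Step 4, the new marks are independent Poisson variables with means $\lambda(\sigma_v)$, where
$$
\lambda(a)=\frac\varepsilon n\sum_uQ_{a\sigma_u}p_u\in[0,Q_{\max}].\tag{6}
$$
Let $\Lambda_n$ be the random matrix whose columns are the vectors (6) along a branch.

**Proposition 1 (Validity of the approximating model).** *Under Assumption M.1, consider a fixed branch in the Poisson version. Let $F$ be a bounded function of the depth-$R$ neighborhood, including its types and marks. Then*
$$
\frac1n\sum_vF(v)-\mathbb E_{\Lambda}F\big|_{\Lambda=\Lambda_n}\longrightarrow0\quad\text{in probability},
$$
*where $\mathbb E_\Lambda$ refers to the tree of density $s$. This expectation is continuous in $(s,Q,\Lambda)$.*

Thus $G_1$ can be reused at every stage, although $\Lambda_n$ depends on it.

### 3.2 Roadmap and Scope of the Asymptotic Theory for CARAT

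The analysis has three steps.

- **Step 1.** Group the types that the current marked tree cannot distinguish. If the current accuracy is too low, some local kernel has a large signal-to-noise ratio in a direction that varies within these groups.
- **Step 2.** Center that kernel by its model-implied expectation, as in (2). The recursion (3) then produces a mark that splits a group. This can happen at most $q-1$ times, so some candidate is accurate.
- **Step 3.** Show that (4) estimates the agreement of every candidate.

Throughout, $n\to\infty$ with $s$ and $k$ fixed. We do not analyze randomly initialized BP itself.

### 3.3 Asymptotic Properties

For $I\subset[q]$, put $\pi_I=\sum_{a\in I}\pi_a$ and $d_I(a)=\sum_{b\in I}Q_{ab}\pi_b$. Call a partition of $[q]$ *equitable for $\Lambda$* if types in the same part have equal rows of $\Lambda$ and equal values of $d_I$ for every part $I$. The parts of the coarsest such partition are the *classes* of $\Lambda$. We write $a\sim b$ for types in the same class.

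For a function $f$ on $[q]$, let $\bar f$ be its $\pi$-weighted average within classes, and let $\tilde f=f-\bar f$. Let $\omega(a)\in\mathbb R^q$ be the $a$th row of $Q$. On the tree with parameters $(t,Q,\Lambda)$, define
$$
\operatorname{acc}(t,\Lambda)=\mathbb E\max_a\Pr(\sigma_o=a\mid Y),\qquad
\tilde\chi_\ell(t)=\mathbb E\sum_{|u|=\ell}\big\|\mathbb E\{\tilde\omega(\sigma_o)\tilde\omega(\sigma_u)^{\mathsf T}\mid Y\}\big\|_F^2 .
$$

**Proposition 2 (Dichotomy).** *Under Assumption M.1, let $0<s_0<s<1$. For every $\Lambda$, either $\operatorname{acc}(s,\Lambda)\ge\alpha(s_0)$, or $\tilde\chi_\ell(s)\to\infty$ as $\ell\to\infty$.*

The second alternative supplies the input for the next result.

**Proposition 3 (Amplification).** *Under Assumption M.1, for each $\beta\in(0,1)$ there is $c_*=c_*(\varepsilon,\beta,Q)>0$ with the following property. For each $r<\infty$ there is $c_1>0$ such that, for all large $n$, whenever $\sigma$ and $K_0$ are fixed and*
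$$
\|AK_0A\|=1,\qquad\|K_0\|_F\le c_*\sqrt n,\qquad\max(\|K_0A\|_F,\|AK_0\|_F)\le r,
$$
*the recursion (3) in the Poisson version satisfies, with probability at least $1-\beta$,*
$$
|e^{\mathsf T}AK_Jz|\ge c_1\|K_Jz\|>0 .
$$
*Here $e$ is any fixed top left singular vector of $AK_0A$ of unit length.*

The threshold $c_*$ does not depend on $r$. This matters because Proposition 2 gives no quantitative control of $r$.

**Theorem 1 (Accuracy of the best candidate).** *Under Assumption M.1, let $0<s_0<s<1$ and $\eta>0$. For all sufficiently large $k$, with probability at least $1-\eta-o(1)$, some candidate satisfies*
$$
\frac1n\sum_v\mathbf 1\{\widehat\sigma_v=\sigma_v\}\ge\alpha(s_0)-\eta .
$$

The candidates are computed without $\pi$ or $Q$. Their number is bounded, so a constant number of randomly sampled labels suffices to select a good one. To select without labels, we use a condition on $\pi$ alone.

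**Assumption M.2.** The vector $\pi$ is known. Whenever $\pi_I=\pi_{I'}$, there is a bijection $\gamma:I\to I'$ with $\pi_{\gamma(a)}=\pi_a$ for all $a\in I$.

Assumption M.2 holds for equal proportions and for every $\pi$ when $q=2$. It also holds when the subset sums of $\pi$ are distinct, hence for almost every $\pi$. It excludes coincidences such as $\pi=(1/2,1/4,1/4)$.

**Theorem 2 (Calibration error).** *Under Assumptions M.1 and M.2, let $k\ge\max(Q_{\max},1/Q_{\min})$. With probability tending to one, every candidate satisfies $|V(\psi,\widehat\theta)-\operatorname{agr}(\widehat\sigma)|\le2/k$.*

Together, these two theorems give our main result.

**Theorem 3 (Accuracy of CARAT).** *Under Assumptions M.1 and M.2, let $\eta>0$. For every $s$ sufficiently close to one, and then every sufficiently large $k$, the CARAT labeling satisfies*
$$
\liminf_{n\to\infty}\Pr\{\operatorname{agr}(\widehat\sigma)\ge\alpha_*-\eta\}\ge1-\eta .
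$$

Replacing $Q$ by $cQ$ replaces $\alpha(t)$ by $\alpha(ct)$, and a monotone function has at most countably many jumps. This gives the following consequence.

**Corollary 1.** *Under Assumptions M.1 and M.2, for all but countably many $c>0$, Theorem 3 holds for the model $(\pi,cQ)$ with $\alpha_*$ replaced by that model's BP accuracy $\alpha(1)$.*

## 4 A Hierarchical Block Model

We illustrate that Theorem 3 reaches structure that violates the KS condition. Take four equally likely types $(i,x)\in\{\pm1\}^2$. For a large constant $D$, let
$$
Q_{(i,x),(i',x')}=\begin{cases}3D+\sqrt{7.2D}\,xx',&i=i',\\ D,&i\ne i'.\end{cases}
$$
The eigenvalues are $2D$, $D$, and $\sqrt{1.8D}$ twice. All eigenfunctions that satisfy the KS condition depend on $i$ alone, and knowledge of $i$ alone gives accuracy $1/2$. We show that $\alpha_*\ge9/16-O(1/D)$.

We use the second moment calculation of Kesten and Stigum (1966). Suppose the mean matrix of a Poisson branching process has row sums at most $d$. Suppose it has an eigenfunction $\varphi$ with $|\varphi|\le1$ and eigenvalue $\mu$, where $\mu^2>d$. Let $S_r$ be $\delta^{-1}\mu^{-r}$ times the sum of $\varphi(\sigma_u)$ over the seeds at depth $r$. Given root type $a$, its mean is $\varphi(a)$. Its largest conditional variance satisfies $v_r\le(d/\mu^2)(1+v_{r-1})$. Hence $\limsup_r v_r\le d/(\mu^2-d)$ for every $\delta>0$.

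At density $0.995$, split the edges into red and blue, with densities $0.005$ and $0.99$. Apply the bound with $\varphi=i$ to the red subtree below each vertex of the blue tree. This gives guesses of $i$ that are independent given the types. By symmetry, they have a common error probability $\xi=O(1/D)$.

Now keep only the blue children guessed to have $i=+1$, and take $\varphi=x\mathbf 1\{i=+1\}$. For large $D$, we may take $d=1.5D$, and
$$
\mu^2=0.99^2(1-\xi)^2\,1.8D\ge1.75D .
$$
So for large $r$, the statistic $S_r$ has means $\pm1$ and second moments at most $8$ under the root types $(+1,\pm1)$. By Cauchy–Schwarz, its two laws have total variation distance at least $1/8$. The same holds for $i=-1$. Guessing $i$ and then testing $x$ gives $\alpha(0.995)\ge9/16-O(1/D)$, as claimed.

## 5 Conclusions

We proved the achievability half of the cavity prediction for sparse block models with arbitrary positive connectivity. Repeated squaring supplies the missing initial information, and calibration against a tree model identifies an accurate labeling.

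The result does not cover zero entries of $Q$. At a jump of $\alpha$, it gives only the left limit. When Assumption M.2 fails, it gives a bounded list rather than one labeling. The required $k$ comes from compactness and may be very large, so we make no claim of practical speed. The conjecture that no polynomial-time algorithm exceeds $\alpha(1)$ remains open.

## Supplement A: The Approximating Model

**Proof of Proposition 1.** Each finite tree with types and marks has a probability that is continuous in the parameters. Scheffé's lemma then gives the continuity claim.

Along one branch, $H_m^*$ is used only through the new marks. By (6), we may therefore realize the marks as $N_{vj}=\mathcal P_{vj}\{(\Lambda_n)_{\sigma_vj}\}$. Here the $\mathcal P_{vj}$ are independent unit-rate Poisson processes, independent of $(\sigma,G_1)$. It suffices to prove convergence uniformly over deterministic $\Lambda\in[0,Q_{\max}]^{q\times m}$ in this representation.

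For fixed $\Lambda$, breadth-first exploration couples the depth-$R$ neighborhoods of two given vertices with two independent trees, with probability $1-o(1)$. So the mean of the average converges and its variance vanishes.

Next, cover the parameter set by finitely many cubes of side $\zeta$. For a given cube, call $v$ exceptional if some mark in its neighborhood varies as $\Lambda$ ranges over the cube. By the same coupling, the fraction of exceptional vertices converges in probability to at most $C\zeta$. At all other vertices, $F$ is constant on the cube. Letting $\zeta\downarrow0$ proves uniform convergence. ∎

Let $P_a$ be the law of $Y$ given $\sigma_o=a$, at a density $t>0$, and let $P=\sum_a\pi_aP_a$. Let $\tau_v$ be the class of $\sigma_v$.

**Lemma 1.**

*(a) Finitely many distinct laws of Poisson processes with finite intensities on a common space are linearly independent.*

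*(b) The coarsest equitable partition exists, and $P_a=P_b$ if and only if $a\sim b$. For each class $I$, there is a local function $F_I$ with $\mathbb E(F_I\mid\sigma_o=a)=\mathbf 1\{a\in I\}$.*

*(c) For every function $f$ and vertex $u$, we have $\mathbb E\{\tilde f(\sigma_u)\mid Y,\tau\}=0$.*

*(d) If $b$ lies in the class $I$, then the $b$th coordinate of $\bar\omega$ is $d_I/\pi_I$.*

*Proof.* (a) Choose a measurable $f$ with values in $[0,1]$ whose integrals $\mu(f)$ under the given intensities are distinct. Such an $f$ exists because only finitely many hyperplanes must be avoided. The expectation of $\prod_x\{1-\xi f(x)\}$, over the points $x$ of the process, is $e^{-\xi\mu(f)}$. These functions of $\xi\in[0,1]$ are linearly independent.

(b) Under $P_a$, the marks of the root and the subtrees of its children form a Poisson process. Its intensity consists of the row $\Lambda_a$ and the measure $t\sum_bQ_{ab}\pi_bP_b$. By (a), the partition defined by $P_a=P_b$ is therefore equitable.

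Conversely, for any equitable partition, the marked tree labeled by parts is itself a branching process. So $P_a$ depends only on the part containing $a$. This proves the first two claims.

By (a), the laws of the different classes are linearly independent. The events $\{Y_R=y\}$ determine signed combinations of these laws. Their probability vectors therefore span all functions on the classes, which gives $F_I$.

(c) Given $(Y,\tau)$, the types form a Markov chain on the tree with root law $\pi(\cdot\mid\tau_o)$. The transition from $a\in I$ to $b\in I'$ has probability $Q_{ab}\pi_b/d_{I'}(a)$. The denominator is constant in $a\in I$, and $\sum_{a\in I}\pi_aQ_{ab}=d_I(b)$ is constant in $b\in I'$. So the transition maps $\pi(\cdot\mid I)$ to $\pi(\cdot\mid I')$. Hence $\sigma_u$ has conditional law $\pi(\cdot\mid\tau_u)$.

(d) For $a\in I'$ and $b\in I$, the coordinate equals $d_{I'}(b)/\pi_{I'}$. Symmetry of $Q$ gives $\pi_Id_{I'}(b)=\pi_{I'}d_I(a)$. ∎

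## Supplement B: The Dichotomy

Fix $\Lambda$. Put
$$
\Gamma_u=\operatorname{cov}\{\omega(\sigma_o),\omega(\sigma_u)\mid Y\},\qquad \chi_\ell(t)=\mathbb E\sum_{|u|=\ell}\|\Gamma_u\|_F^2 .
$$
Define $\bar\chi_\ell(t)$ in the same way, with $\bar\omega$ in place of $\omega$.

**Lemma 2.** *If $t\le1$ and $\inf_{\ell\ge1}\chi_\ell(t)=0$, then $\alpha(t)\le\operatorname{acc}(t,\Lambda)$.*

*Proof.* Add seeds at rate $\delta$. Let $\rho$ be the posterior of $\sigma_o$ given $Y$. Let $\rho^r$ be its posterior given $Y$ and the seeds at depths less than $r$. Put $x_r=\mathbb E\|Q(\rho^r-\rho)\|^2$, so that $x_0=0$. We claim that
$$
x_{r+\ell+1}\le C\chi_\ell x_r+C_\ell(x_r^2+\delta),\tag{7}
$$
where $C$ does not depend on $\ell$, and neither constant depends on $r$ or $\delta$.

*A likelihood ratio.* With probability at least $1-C_\ell\delta$, there is no seed at depth at most $\ell$. We may thus ignore those seeds, at a cost of $C_\ell\delta$.

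Let $W$ be the set of vertices at depth $\ell+1$. For $w\in W$, let $Y^w$ be its marked subtree, and let $Z^w$ be the seed data in the first $r$ levels of that subtree. Let $\rho_w$ and $\rho_w'$ be the values of $\rho$ and $\rho^r$ computed from these data. Given $Y$, the types at depth at most $\ell$ have law proportional to
$$
\prod_{|v|\le\ell}\pi_{\sigma_v}e^{-td_{[q]}(\sigma_v)}\Pr(N_v\mid\sigma_v)\prod_{0<|v|\le\ell}Q_{\sigma_{v^-}\sigma_v}\prod_{w\in W}(Q\rho_w)(\sigma_{w^-}).\tag{8}
$$
Write $\langle\cdot\rangle$ and $\operatorname{cov}$ for the mean and covariance under (8), and put $\omega_o=\omega(\sigma_o)$.

Let $\mathbb E^0$ denote expectation when, given $Y$, the $Z^w$ are drawn independently from $P(\cdot\mid Y^w)$. Given $Y$ and the types at depth at most $\ell$, their true law has the following density with respect to this reference law:
$$
L=\prod_{w\in W}\{1+f_w(\sigma_{w^-})\},\qquad 1+f_w(a)=\frac{(Q\rho_w')(a)}{(Q\rho_w)(a)}\ge c_0:=\frac{Q_{\min}}{Q_{\max}} .
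$$
Under $\mathbb E^0$, the $f_w$ are independent and centered. Put $v_w=\mathbb E^0\|Q(\rho_w'-\rho_w)\|^2$. This is a function of $Y^w$ whose mean under $P$ is $x_r$, and $\mathbb E^0\|f_w\|_\infty^2\le Cv_w$. By Bayes' formula, the quantity to be bounded is
$$
\mathbb E\,\mathbb E^0\big[\|\operatorname{cov}(\omega_o,L)\|^2/\langle L\rangle\big].\tag{9}
$$

*Higher-order terms.* We may assume that $W$ is nonempty. If at most one $w$ has $\|f_w\|_\infty>1/(2|W|)$, then $L\ge c_0/2$. Hence the event $\langle L\rangle<c_0/2$ has reference probability at most $C|W|^4\sum_{w\ne w'}v_wv_{w'}$. On this event the integrand in (9) is bounded, because $\|\operatorname{cov}(\omega_o,L)\|\le C\langle L\rangle$.

Off this event, bound the denominator below by $c_0/2$ and drop the restriction to the event. Then expand $L$ over subsets of $W$. The terms are orthogonal under $\mathbb E^0$. So the inner expectation in (9) is at most
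$$
C\sum_w\mathbb E^0\|\operatorname{cov}\{\omega_o,f_w(\sigma_{w^-})\}\|^2+C\sum_{S\subset W,\,|S|\ge2}\ \prod_{w\in S}Cv_w+C|W|^4\sum_{w\ne w'}v_wv_{w'} .
$$
Condition on the shape of the first $\ell+1$ generations and on the types at depth at most $\ell$. The $Y^w$ are then independent, with densities at most $1/c_0$ with respect to $P$. Since $x_r$ is bounded, the last two terms have expectation at most $Cx_r^2\,\mathbb EC^{|W|}$. This last expectation is finite, as one sees by iterating the Poisson generating function.

*First-order terms.* Fix $w$ and let $u=w^-$. Let $\langle\cdot\rangle'$ and $\operatorname{cov}'$ refer to the tree $Y^{-w}$, in which the subtree of $w$ is deleted. This deletion removes the factor $g=(Q\rho_w)(\sigma_u)\ge Q_{\min}$ from (8). With $g_1=\{Q(\rho_w'-\rho_w)\}(\sigma_u)$, we have
$$
\operatorname{cov}\{\omega_o,f_w(\sigma_u)\}=\frac{\operatorname{cov}'(\omega_o,g_1)}{\langle g\rangle'}-\frac{\operatorname{cov}'(\omega_o,g)\,\langle g_1\rangle'}{(\langle g\rangle')^2}.
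$$
Here $g=\omega(\sigma_u)^{\mathsf T}\rho_w$ and $g_1=\omega(\sigma_u)^{\mathsf T}Q^+Q(\rho_w'-\rho_w)$, where $Q^+$ is the pseudoinverse. Thus the $w$th first-order term is at most $C\|\Gamma_u(Y^{-w})\|_F^2\,v_w$.

For a Poisson process $\Pi$ with intensity $\mu$ and a nonnegative function $G$, the Mecke formula states that
$$
\mathbb E\sum_{x\in\Pi}G(x,\Pi-\delta_x)=\int\mathbb EG(x,\Pi)\,\mu(dx)
$$
(Last and Penrose, 2017, Chapter 4). Given the first $\ell$ generations and their types, the child subtrees of the vertices at depth $\ell$ form independent Poisson processes. Their intensities are at most $Q_{\max}P$. The first-order terms therefore have total expectation at most $C\chi_\ell x_r$. This proves (7).

*Conclusion.* Choose $\ell$ with $C\chi_\ell\le1/4$. If $2C_\ell^2\delta\le1/4$, induction in (7) gives $x_r\le2C_\ell\delta$ for all multiples $r$ of $\ell+1$. By martingale convergence, $x_\infty\le2C_\ell\delta$.

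Finally, use (8) with $\ell=0$. When the root is not a seed, $\rho^\infty$ is obtained from $\rho$ by replacing each factor $Q\rho_w$ by $Q\rho_w^\infty$. These finitely many factors are bounded below, and their differences vanish in probability as $\delta\downarrow0$. Hence $\mathbb E\|\rho^\infty-\rho\|\to0$. Since $\alpha(t,\delta)\le\mathbb E\max_a\rho^\infty(a)$, the lemma follows. ∎

**Lemma 3.** *For almost every $t\in(0,1)$, we have $\sum_\ell\bar\chi_\ell(t)<\infty$.*

*Proof.* Let $\varphi$ be a coordinate of $\bar\omega(\sigma_o)$, and let $U(t)=\mathbb E[\{\mathbb E(\varphi\mid Y)\}^2]$ at density $t$.

Generate a tree of density $t+\xi$, and flag each edge independently with probability $\xi/(t+\xi)$. Let $Y'$ be the marked tree together with its flags. Let $Y$ be the root component after the flagged edges are deleted, which has density $t$. The flags carry no information on the types, so
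$$
U(t+\xi)-U(t)=\mathbb E\big[\{\mathbb E(\varphi\mid Y')-\mathbb E(\varphi\mid Y)\}^2\big].
$$
Thus $U$ is monotone and has a finite derivative almost everywhere. Fix such a $t$, a class $I$ and a depth $R$. With $u$ ranging over the vertices of $Y$, put
$$
c_u=\operatorname{cov}\{\varphi,d_I(\sigma_u)\mid Y\},\qquad X_R=\mathbb E\sum_{|u|\le R}c_u^2,\qquad S=\sum_{|u|\le R}c_u\sum_{w}F_I(Y'^{\,w}).
$$
The inner sum runs over the children joined to $u$ by flagged edges, and $F_I$ is given by Lemma 1(b) at density $t$.

Given $Y$ and its types, the inner sums are independent compound Poisson variables. Their means are $\xi d_I(\sigma_u)+o(\xi)$, and their variances are at most $C\xi$. Therefore, as $\xi\downarrow0$,
$$
\mathbb E[\{\varphi-\mathbb E(\varphi\mid Y)\}S]=\xi X_R+o(\xi),\qquad\mathbb ES^2\le C\xi X_R+O(\xi^2),
$$
with $C$ independent of $R$. Since $S$ is a function of $Y'$, Cauchy–Schwarz gives $X_R\le CU'(t)$. Let $R\to\infty$, and apply Lemma 1(d) to the finitely many pairs $(\varphi,I)$. ∎

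**Proof of Proposition 2.** Choose $t\in(s_0,s)$ as in Lemma 3. If $\inf_\ell\chi_\ell(t)=0$, then Lemma 2 and monotonicity in the density give
$$
\alpha(s_0)\le\alpha(t)\le\operatorname{acc}(t,\Lambda)\le\operatorname{acc}(s,\Lambda).
$$

Otherwise, substitute $\omega=\bar\omega+\tilde\omega$ in $\Gamma_u$. By Lemma 1(c), the cross terms and the conditional means of $\tilde\omega$ vanish. Hence $\chi_\ell\le2\bar\chi_\ell+2\tilde\chi_\ell$, and so $\liminf_\ell\tilde\chi_\ell(t)>0$.

Obtain the tree of density $t$ from the tree of density $s$ by keeping each edge with probability $t/s$. A vertex at depth $\ell$ stays connected to the root with probability $(t/s)^\ell$, independently of the types and marks. Conditional Jensen's inequality, applied to each surviving vertex, gives
$$
\tilde\chi_\ell(t)\le(t/s)^\ell\tilde\chi_\ell(s).
$$
Therefore $\tilde\chi_\ell(s)\to\infty$. ∎

## Supplement C: Amplification

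**Proof of Proposition 3.** Write $\varepsilon^{-1}2^jH_{m,j}=A+Z$ and $\varepsilon^{-1}2^jH_{m,j}'=A+Z'$. The entries of $Z$ and $Z'$ are independent and centered, with variances at most $Q_{\max}2^j/(\varepsilon n)$. So, for fixed matrices $X$ and $X'$,
$$
\mathbb E\|XZX'\|_F^2\le\frac{Q_{\max}2^j}{\varepsilon n}\|X\|_F^2\|X'\|_F^2 ,
$$
and likewise for $Z'$. Put $\Xi_j=ZA+AZ'+ZZ'$, so that $K_{j+1}=K_j(A^2+\Xi_j)K_j^{\mathsf T}$. Apply the last bound once to each of the first two terms of $\Xi_j$, and twice to the third, using $\|I_n\|_F^2=n$. This gives
$$
\mathbb E\|X\Xi_jX'\|_F^2\le\frac{C4^j}{\varepsilon^2n}\|X\|_F^2\|X'\|_F^2 .
$$

The matrix $\Xi_j$ is independent of $K_j$. Apply Markov's inequality, with failure probability $\beta2^{-j}/16$, to each of the four pairs $X\in\{K_j,AK_j\}$ and $X'\in\{K_j^{\mathsf T},K_j^{\mathsf T}A\}$. With probability at least $1-\beta/2$, all these pairs satisfy, for all $j<J$,
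$$
\|X\Xi_jX'\|_F\le C_14^jn^{-1/2}\|X\|_F\|X'\|_F,\qquad C_1=C_1(\varepsilon,\beta,Q).
$$

Work on this event, and define
$$
B_j=AK_jA,\qquad r_j=\max(\|K_jA\|_F,\|AK_j\|_F),\qquad\nu_j=C_14^{j+2}n^{-1/2}\|K_j\|_F .
$$
The recursion yields
$$
\begin{aligned}
\|B_{j+1}-B_jB_j^{\mathsf T}\|&\le C_14^jn^{-1/2}r_j^2,\\
r_{j+1}&\le r_j(\|B_j\|+\nu_j/16),\\
\nu_{j+1}&\le\nu_j^2/4+C_14^{j+3}n^{-1/2}r_j^2 .
\end{aligned}\tag{10}
$$
Take $c_*=1/(32C_1)$, so that $\nu_0\le1/2$. For large $n$ and all $j\le J$, we claim that
$$
r_j\le2r,\qquad\nu_j\le2^{-2^j}+n^{-1/3},\qquad\|B_j-(B_0B_0^{\mathsf T})^{2^{j-1}}\|\le4^jn^{-1/3}\ \ (j\ge1).
$$

Suppose these bounds hold up to $j$. Since $4^J=O(\log^2n)$, the terms in (10) containing $n^{-1/2}$ are at most $n^{-1/3}/2$. This gives the bound on $\nu_{j+1}$. Because $\|B_0\|=1$, forming $B_jB_j^{\mathsf T}$ at most triples the error in $B_j$, which gives the bound on $B_{j+1}$. Finally,
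$$
r_{j+1}\le r\prod_{i\le j}(1+4^in^{-1/3}+\nu_i/16)\le re^{1/16+o(1)}\le2r .
$$
This proves the claim.

Since $2^{J-1}\ge\log_2n$, we have $\nu_{J-1}\le2n^{-1/3}$. The last line of (10) then gives $\|K_J\|_F\le4r^2+1$. Also $e^{\mathsf T}B_Je\ge1/2$, which implies $\|K_J^{\mathsf T}Ae\|\ge1/(2Q_{\max})$.

By the bound on the Gaussian density and by Markov's inequality, each of the inequalities
$$
|e^{\mathsf T}AK_Jz|\ge\frac{\beta}{8Q_{\max}},\qquad\|K_Jz\|\le\frac{2(4r^2+1)}{\sqrt\beta}
$$
fails with probability at most $\beta/4$. This proves the proposition. ∎

## Supplement D: Accuracy of the Best Candidate

We work in the Poisson version, with $\beta=\eta/(qC_0)$ and $\eta<1$. Let $\mathcal F_m$ be generated by $\sigma$, $G_1$, and all arcs and random numbers of the first $m$ stages.

**Lemma 4.** *Let $m\le q-2$, and suppose that $\Lambda^\circ\in[0,Q_{\max}]^{q\times m}$ satisfies $\tilde\chi_\ell(s)\to\infty$. There are a rational instruction, a neighborhood $O_0$ of $\Lambda^\circ$, and $c_2>0$ with the following property. Apply the instruction after any fixed branch of length $m$. On the event $\{\Lambda_n\in O_0\}$, the new column (6) satisfies*
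$$
\max_{a\sim b}|\lambda(a)-\lambda(b)|\ge c_2
$$
*with conditional probability at least $1-\beta-o_p(1)$ given $\mathcal F_m$. Here $\sim$ refers to $\Lambda^\circ$.*

*Proof.* All tree expectations below are taken at $(s,Q,\Lambda^\circ)$. Write $\omega_a$ for the $a$th coordinate of $\omega$.

*The kernel.* For types $a_0,b_0$, let
$$
\kappa(y,u)=\mathbb E\{\tilde\omega_{a_0}(\sigma_o)\tilde\omega_{b_0}(\sigma_u)\mid Y_R=y\}
$$
for $|u|=\ell$ and $y$ in a finite set, and let $\kappa=0$ otherwise. By the hypothesis and martingale convergence, we can choose $a_0,b_0,\ell$, then $R\ge2\ell$, and then the finite set, so that
$$
\chi:=\mathbb E\sum_u\kappa(Y_R,u)^2\ge 8/(\pi_{\min}c_*)^2 .
$$

*The centering.* For classes $I,I'$, put
$$
b_{II'}=\mathbb E\sum_u\kappa(Y_R,u)\mathbf 1\{\tau_o=I,\tau_u=I'\}.
$$
With $F_I$ from Lemma 1(b), take
$$
K_0(v,u)=\kappa(v,u)-\frac1n\sum_{I,I'}\frac{b_{II'}}{\pi_I\pi_{I'}}F_I(v)F_{I'}(u).
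$$
This has the form (2). Its absolute row and column sums are bounded by a constant, and hence so are $\|K_0A\|_F$ and $\|AK_0\|_F$. We choose this constant so that it remains valid when each coefficient of the tables changes by at most one.

The entries of $B_0=AK_0A$ are $D_n(\sigma_v,\sigma_u)/n$, where
$$
D_n(a,b)=\frac1n\sum_{v,u}\omega_a(\sigma_v)K_0(v,u)\omega_b(\sigma_u).
$$
By Proposition 1, $D_n$ is within $o_p(1)$ of a continuous function of $\Lambda_n$ and of the table coefficients. To evaluate that function at $\Lambda^\circ$, split $\omega=\bar\omega+\tilde\omega$. The cross terms vanish by Lemma 1(c). The term involving $\bar\omega$ at both ends cancels against the centering. What remains is
$$
D^\circ(a,b)=\mathbb E\sum_u\tilde\omega_a(\sigma_o)\kappa(Y_R,u)\tilde\omega_b(\sigma_u).
$$
We have $D^\circ(a_0,b_0)=\chi$. Also, $\sum_{a\in I}\pi_a\omega_a=d_I$ is constant on classes, so
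$$
\sum_{a\in I}\pi_aD^\circ(a,b)=0\quad\text{for every class }I\text{ and type }b.\tag{11}
$$

Given $\zeta>0$, take rational coefficients close enough to these, and take $O_0$ small enough. Let $\widehat\pi$ be the vector of empirical type proportions. On $\{\Lambda_n\in O_0\}$, outside an $\mathcal F_m$-measurable event of probability $o(1)$, we then have
$$
\max_{a,b}|D_n(a,b)-D^\circ(a,b)|\le\zeta,\qquad\|\widehat\pi-\pi\|\le\zeta,\qquad\|K_0\|_F^2\le2\chi n .
$$
For small $\zeta$, it follows that
$$
\|B_0\|\ge(\widehat\pi_{a_0}\widehat\pi_{b_0})^{1/2}D_n(a_0,b_0)\ge\pi_{\min}\chi/2 .
$$

Rescaling $K_0$ does not change $h$. Proposition 3 therefore applies to $K_0/\|B_0\|$, with constants $r$ and $c_1$ that do not depend on $\zeta$. With conditional probability at least $1-\beta$, we obtain $|e^{\mathsf T}Ah|\ge c_1\sqrt n$.

*The new column.* Write $(Ah)_v=g(\sigma_v)$, so that $|g|\le Q_{\max}$. Write $e=B_0e'/\|B_0\|$ with $\|e'\|=1$. Then $e_v=f(\sigma_v)/\sqrt n$, where
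$$
f(a)=\frac1{\sqrt n\,\|B_0\|}\sum_uD_n(a,\sigma_u)e_u' .
$$
Thus $\sum_a\widehat\pi_af(a)^2=1$ and $|\sum_a\widehat\pi_af(a)g(a)|\ge c_1$.

Define $f^\circ$ by the same formula with $D^\circ$ in place of $D_n$. Then $|f-f^\circ|\le\zeta/\|B_0\|$, and $f^\circ$ has $\pi$-mean zero on each class by (11). Fix $\zeta$ so small that
$$
\Big|\sum_a\pi_af^\circ(a)g(a)\Big|\ge c_1/2,\qquad\sum_a\pi_a|f^\circ(a)|\le2 .
$$
Then $|g(a)-g(b)|\ge c_1/4$ for some $a\sim b$.

Since $\|h\|^2=n$, clipping changes each $g(a)$ by at most $Q_{\max}/M$. Take an integer $M\ge16Q_{\max}/c_1$, so that the difference remains at least $c_1/8$. The constant part of $p$ contributes $o_p(1)$ to $\lambda(a)-\lambda(b)$, because $d_{[q]}(a)=d_{[q]}(b)$. The lemma follows with $c_2=\varepsilon c_1/(32M)$. ∎

**Proof of Theorem 1.** Call a candidate *good* if it satisfies the inequality in the theorem. We prove the following claim by downward induction on $m\le q-1$.

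*Claim.* Suppose $\Lambda^\circ\in[0,Q_{\max}]^{q\times m}$ has at least $m+1$ classes. Then it has an open neighborhood $O$ such that the following holds for all large $k$ and every fixed branch of length $m$. On $\{\Lambda_n\in O\}$, this branch or one of its extensions yields a good candidate with conditional probability at least $1-(q-1-m)\beta-o_p(1)$ given $\mathcal F_m$.

Suppose first that $\operatorname{acc}(s,\Lambda^\circ)\ge\alpha(s_0)$. By martingale convergence, some classifier guesses the root correctly with probability greater than $\alpha(s_0)-\eta/2$. By continuity, it does so on a neighborhood $O$, and Proposition 1 gives the claim. This covers $m=q-1$: the classes are then singletons, so $\tilde\omega=0$ and the first alternative of Proposition 2 holds.

Otherwise $m\le q-2$, and Proposition 2 allows us to apply Lemma 4. Consider the compact set
$$
\mathcal K=\Big\{\lambda\in[0,Q_{\max}]^q:\max_{a\sim b}|\lambda(a)-\lambda(b)|\ge c_2\Big\}.
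$$
For $\lambda\in\mathcal K$, the classes of $(\Lambda^\circ,\lambda)$ refine those of $\Lambda^\circ$ and split at least one of them. The induction hypothesis therefore gives a neighborhood of each point of $\{\Lambda^\circ\}\times\mathcal K$. Finitely many of these neighborhoods cover that set. By compactness, they also cover $O\times\mathcal K$ for some neighborhood $O\subset O_0$ of $\Lambda^\circ$.

Take $k$ large enough for these finitely many neighborhoods and for the instruction of Lemma 4. On $\{\Lambda_n\in O\}$, the new column lies in $\mathcal K$ with conditional probability at least $1-\beta-o_p(1)$. In that case, apply the induction hypothesis to the first neighborhood that contains the enlarged matrix. This choice is $\mathcal F_{m+1}$-measurable, so the failure probability increases by only $\beta+o_p(1)$. The claim follows.

For $m=0$ there are no marks, and the parameter set is a single point. A good candidate therefore exists with probability at least $1-q\beta-o(1)$. Inequality (5) completes the proof. ∎

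## Supplement E: Calibration

**Proof of Theorem 2.** We first show that $V$ is identified. Suppose $\theta,\theta'\in\Theta_{m,k}$ give the same law of $Y$, that is,
$$
\sum_a\pi_aP_a^\theta=\sum_a\pi_aP_a^{\theta'} .
$$
All the components are laws of Poisson processes on one space. By Lemma 1(a), for each such law $P'$, the sets $\{a:P_a^\theta=P'\}$ and $\{a:P_a^{\theta'}=P'\}$ have the same $\pi$-mass. Assumption M.2 gives a weight-preserving bijection between them.

These bijections combine into a permutation $\gamma$ with $\pi_{\gamma(a)}=\pi_a$ and $P^{\theta'}_{\gamma(a)}=P_a^\theta$. Hence $V(\psi,\theta)=V(\psi,\theta')$ for every classifier $\psi$.

Write $\|T-T'\|_{\mathcal S}=\sum_{E\in\mathcal S}|T(E)-T'(E)|$. There are a finite family $\mathcal S$ and $\xi>0$ such that, on $\Theta_{m,k}$ and for every retained classifier,
$$
\|T_\theta-T_{\theta'}\|_{\mathcal S}\le\xi\quad\Longrightarrow\quad|V(\psi,\theta)-V(\psi,\theta')|\le1/k .\tag{12}
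$$
If not, let $\mathcal S$ exhaust the countably many events $\{Y_R=y\}$, and let $\xi\downarrow0$. Compactness and continuity would give two parameters with the same law of $Y$ but different values of $V$, a contradiction.

Choose the grid $\mathcal G$ so that each $\theta\in\Theta_{m,k}$ has some $\theta'\in\mathcal G$ with $\|T_\theta-T_{\theta'}\|_{\mathcal S}\le\xi/4$.

For each branch, $\theta_n=(Q,\Lambda_n)$ lies in $\Theta_{m,k}$. By Proposition 1, $\|\widehat T-T_{\theta_n}\|_{\mathcal S}\le\xi/4$ with probability tending to one. On this event, (4) gives $\|\widehat T-T_{\widehat\theta}\|_{\mathcal S}\le\xi/2$, so (12) applies to $\widehat\theta$ and $\theta_n$.

Proposition 1, applied to each permutation, also gives $\operatorname{agr}(\widehat\sigma)-V(\psi,\theta_n)\to0$ in probability. A union bound over the finitely many candidates and inequality (5) finish the proof. ∎

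**Proof of Theorem 3.** Choose $s_0<1$ with $\alpha(s_0)\ge\alpha_*-\eta/3$, and take any $s\in(s_0,1)$. Apply Theorem 1 with tolerance $\eta/3$, and take $k\ge12/\eta$ large enough for Theorems 1 and 2. By Theorem 2, with probability tending to one, the selected candidate has agreement within $4/k\le\eta/3$ of the best candidate. The result follows. ∎
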